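\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmarginratio={1:1},vmarginratio={1:1},textwidth=15cm,textheight=21cm,heightrounded]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathcal G}
\newcommand{\D}{\mathcal D}
\newcommand{\M}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Finite time blow-up in the energy space for a mass supercritical NLS, with or without a partial confinement}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the focusing NLS equation in $\R^N$ with a mass supercritical and energy subcritical power, and with a harmonic confinement in any number of directions, possibly none. By Glassey's argument, a solution with negative energy and finite variance blows up in finite time. It is an old question whether the assumption on the variance can be removed without imposing a symmetry. We prove that it can, in every dimension and for all such powers. The proof uses virial identities in which the vector field is built from the density of the solution. For the cigar-shaped model in $\R^3$, we then determine exactly which solutions blow up below the mountain pass level of Jeanjean and Song. We also prove their instability conjecture, in the strong form of instability by blow-up.
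\end{abstract}

{\small \noindent Key Words: NLS equations; Blow-up; Infinite variance; Partial confinement; Strong instability.}

\section{Introduction}

This paper concerns the blow-up of finite energy solutions of the \emph{mass supercritical} equation
\begin{equation}\label{nls}
\mathrm i\,\partial_t\psi=-\Delta\psi+V\psi-|\psi|^{p-1}\psi\quad\text{in }\R^N,\qquad V(x)=x_1^2+\dots+x_d^2 .
\end{equation}
Here $N\ge1$ and $0\le d\le N$, so that $d=0$ is the equation without potential and $0<d<N$ is a \emph{partial confinement}. We always assume that $p>1$ satisfies
\[
0<s<1,\qquad\text{where}\quad s:=\frac N2-\frac2{p-1}.
\]
The energy space $H$ consists of the complex valued functions with
\[
\|u\|_H^2:=\int_{\R^N}\bigl(|\nabla u|^2+(V+1)|u|^2\bigr)dx<\infty .
\]
Each $\psi_0\in H$ generates a maximal solution $\psi\in C([0,T^+),H)$, and $\|\nabla\psi(t)\|_2\to\infty$ as $t\to T^+$ if $T^+<\infty$, see \cite{Caz,ACS}. The mass $M(u):=\|u\|_2^2$ and the energy
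\[
E(u):=\frac12\int_{\R^N}(|\nabla u|^2+V|u|^2)dx-\frac1{p+1}\int_{\R^N}|u|^{p+1}dx
\]
are conserved. To each direction corresponds a Pohozaev functional,
\[
Q_i(u):=\|\partial_iu\|_2^2-\one_{\{i\le d\}}\|x_iu\|_2^2-\frac{p-1}{2p+2}\int_{\R^N}|u|^{p+1}dx,\qquad 1\le i\le N .
\]
If $x_i\psi_0\in L^2$, which is automatic only for $i\le d$, then
\begin{equation}\label{virial}
\frac{d^2}{dt^2}\|x_i\psi\|_2^2=8\,Q_i(\psi).
\end{equation}
As $\sum_iQ_i\le2E$, negative energy and finite variance imply $T^+<\infty$. This is Glassey's theorem \cite{Gl}.

It has long been expected that finite variance is unnecessary. Ogawa and Tsutsumi removed it for radial data when $N\geq2$ and $p\le5$, and for the quintic equation on the line \cite{OT1,OT2}. Martel \cite{Ma} allowed data which are radial in some variables and have finite variance in the others. For general data, the results of \cite{HR,AN,DWZ}, and of \cite{AC} for a partial confinement, give an alternative: either $T^+<\infty$, or the solution is global and unbounded. Our main result excludes the second possibility.

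\begin{theorem}\label{thmblowup}
Let $\psi_0\in H$. If there exist $\theta_1,\dots,\theta_N\ge0$ such that
\[
\sup_{0\le t<T^+}\ \sum_{i=1}^N\theta_iQ_i(\psi(t))<0,
\]
then $T^+<\infty$. In particular, $T^+<\infty$ in each of the following cases:
\begin{itemize}
\item[(i)] $E(\psi_0)<0$;
\item[(ii)] $d=0$, $E(\psi_0)<E(R)$ and $\|\nabla\psi_0\|_2>\|\nabla R\|_2$, where $R$ is the ground state soliton having the same mass as $\psi_0$.
\end{itemize}
\end{theorem}

It follows from a property of all global solutions.

\begin{theorem}\label{thmglobal}
Let $\psi_0\in H$ and $T^+=\infty$. Then
\begin{align}
&\sup_{T\ge1}\ \frac1T\int_0^T\|\psi(t)\|_H^2\,dt<\infty,\label{average}\\
&\liminf_{T\to\infty}\frac1{T^2}\int_0^T(T-t)\,Q_i(\psi(t))\,dt\ge0,\qquad 1\le i\le N.\label{meanvirial}
\end{align}
\end{theorem}

Our motivation comes from the cigar-shaped model $N=3$, $d=2$, $7/3<p<5$. On the sphere $S_\mu:=\{u\in H:M(u)=\mu\}$, a stable set of local minimizers of $E$ was found in \cite{BBJV}. A second positive critical point was obtained in \cite{WW} for small $\mu$, and by Jeanjean and Song \cite{JS} for
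\begin{equation}\label{mu1}
0<\mu<\mu_1:=\frac{(3p-7)^{\frac{3p-7}{2p-2}}(2p+2)^{\frac2{p-1}}}{(3p-3)^{\frac32}\,C_{p+1}^{\frac2{p-1}}\,2^{\frac{2p-2}{3p-7}}},
\end{equation}
where $C_{p+1}$ is the best constant in
\begin{equation}\label{gn}
\|u\|_{p+1}^{p+1}\le C_{p+1}\|\nabla u\|_2^{\frac{3p-3}2}\|u\|_2^{\frac{5-p}2}.
\end{equation}
To describe its level, put
\[
\G_\mu:=\Bigl\{u\in S_\mu:\|\nabla u\|_2^2>\tfrac{3p-3}{2p+2}\|u\|_{p+1}^{p+1}\Bigr\},\qquad \nu_\mu:=\inf_{\partial\G_\mu}E,
\]
and let $E_0$ be the quadratic part of $E$. As in \cite[Lemma 2.8]{JS}, we take for $w_0$ the ground state of the planar oscillator times a widely spread function of $x_3$, truncated far away, and for $w_1$ a concentrated function. We only use that
\[
0\le w_0\in\G_\mu,\quad E_0(w_0)<\nu_\mu,\qquad 0\le w_1\in S_\mu\setminus\G_\mu,\quad E(w_1)<\nu_\mu .
\]
The mountain pass level $m_\mu\ge\nu_\mu$ is the infimum, over the paths in $S_\mu$ from $w_0$ to $w_1$, of the maximum of $E$. By \cite[Theorems 1.2 and 1.4]{JS} there is a positive critical point $u_2$ at this level, radially decreasing in $(x_1,x_2)$. Its standing wave is unstable for small $\mu$, see \cite{JS} and the large frequency results of \cite{SH,Zh}. Jeanjean and Song conjectured that it is orbitally unstable in the whole range \eqref{mu1}. We prove this with the help of the mass preserving dilation
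\begin{equation}\label{dilation}
u^a(x):=a^{1+\frac\sigma4}\,u(ax_1,ax_2,a^{\frac\sigma2}x_3),\qquad \sigma:=\frac2{1-s}.
\end{equation}

\begin{theorem}\label{thmcigar}
Let $N=3$, $d=2$, $7/3<p<5$ and $0<\mu<\mu_1$.
\begin{itemize}
\item[(i)] Let $\psi_0\in S_\mu$ with $E(\psi_0)<m_\mu$. If $\sup_{a\ge1}E(\psi_0^a)<m_\mu$, the solution blows up in finite time in both time directions. Otherwise it is global and bounded in $H$.
\item[(ii)] Let $u\in S_\mu$ be a positive critical point at the level $m_\mu$ which is radially nonincreasing in $(x_1,x_2)$, for instance $u=u_2$. Then the solution with datum $u^a$ blows up in finite time for every $a>1$. Hence the standing wave of $u$ is strongly unstable.
\end{itemize}
\end{theorem}

Let us describe the proof of Theorem \ref{thmglobal}. Truncating the weight in \eqref{virial} produces an error $\int|\psi|^{p+1}$ over the region where the weight is not quadratic. Little mass lies there, but for a supercritical power this gives no control. We therefore let the vector field of the virial identity depend on the density $|\psi(t)|^2$. It remains bounded, and it expands wherever the density concentrates.

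When $s\le1/2$, concentration requires a definite amount of mass per unit length, and so it can be seen on one-dimensional marginals. We use a concave functional of the marginal, which is a saturated version of the interaction Morawetz functionals of \cite{CKSTT,PV}. By concavity, the motion of the vector field contributes with the favourable sign.

When $s>1/2$, thin filaments of small mass can carry a large potential energy, and marginals no longer suffice. However, the concentration set has dimension at most $2s<2$, and expanding it in $N-1$ directions is enough since $N-1>4/(p-1)$. We achieve this by many small corrections at successive scales, each obtained from a planar Monge--Amp\`ere equation. The corrections have mean zero with respect to the density, and this makes their time derivatives almost orthogonal. The construction is in the spirit of those of Lipschitz maps with prescribed behaviour on a null set \cite{ACP}.

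Theorem \ref{thmcigar} follows the scheme of \cite{BC}. The comparison of $E$ with a Pohozaev functional along dilations is inspired by Ohta's work on action ground states \cite{Oh1,Oh2}. We do not use that $u_2$ is such a ground state. The main point is instead a minimax characterization of $m_\mu$.

Section \ref{secprel} collects the conservation laws and three lemmas. Theorems \ref{thmblowup} and \ref{thmglobal} are proved in Section \ref{secRN}. Section \ref{secR3} contains the proof of Theorem \ref{thmcigar} and ends with a remark on what is left open.

\section{Preliminaries}\label{secprel}

In this section and the next, $\psi$ is a solution on $[0,\infty)$ with mass $\mu>0$, and constants may depend on $N$, $p$ and $\psi_0$. We set
\[
\rho:=|\psi|^2,\qquad J:=2\operatorname{Im}(\bar\psi\nabla\psi),\qquad P:=\frac{p-1}{2p+2}|\psi|^{p+1},\qquad K(t):=\|\psi(t)\|_H^2\ge\mu .
\]
For a smooth function $f$ and a smooth vector field $X$, bounded together with their derivatives, the local conservation laws of mass and momentum read
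\begin{align}
\frac d{dt}\int f\rho&=\int\nabla f\cdot J,\label{mass}\\
\frac d{dt}\int X\cdot J&=4\operatorname{Re}\int\nabla\bar\psi\cdot DX\nabla\psi-4\int P\dv X-\int\rho\,\Delta\dv X-2\int\rho\,X\cdot\nabla V.\label{momentum}
\end{align}
Since $N-2s=4/(p-1)$, conservation of mass and energy gives
\begin{equation}\label{energy}
(N-2s)\int P=K-\mu-2E(\psi_0).
\end{equation}
In particular $\int P\le CK$. We write $\M$ for the Hardy--Littlewood maximal operator.

Our first lemma gives a convex function with small gradient whose Laplacian is of order one on a thin set.

\begin{lemma}\label{lemconvex}
Let $N\ge2$, let $A$ be large, let $\Pi$ be the orthogonal projection onto a two-dimensional subspace, and let $S\subset[-1,1]^N$ have at most $A^2$ points. There is a smooth convex function $\phi=\phi_{\Pi,S}$ on $[-1,1]^N$, depending only on $\Pi x$, such that
\[
|\nabla\phi|\le CA^{-1}(\#S)^{1/2},\qquad \Delta\phi(x)\ge1\quad\text{if }\operatorname{dist}(x,S)\le\sqrt N/A .
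\]
Here $C$ depends only on $N$, and $\|\phi\|_{C^4}\le\Gamma_A$ with $\Gamma_A$ depending only on $N$ and $A$.
\end{lemma}

\begin{proof}
Consider the disc of radius $\sqrt N+2$ in the range of $\Pi$. By Alexandrov's existence theorem and maximum principle \cite[Theorems 1.6.2 and 1.4.2]{Gu}, there is a convex function $\varphi$, vanishing on the boundary, with Monge--Amp\`ere measure $A^{-2}\sum_{\xi\in S}\delta_{\Pi\xi}$, and $|\varphi|\le CA^{-1}(\#S)^{1/2}$. By convexity, $\nabla\varphi$ obeys a bound of the same form on the disc of radius $\sqrt N+1$.

At $y\in\Pi S$ the subdifferential has area at least $A^{-2}$, hence diameter at least $A^{-1}$. Thus
\[
\varphi(y+h)+\varphi(y-h)-2\varphi(y)\ge A^{-1}|e\cdot h|
\]
for some unit vector $e$. The mean of $\varphi-\varphi(y)$ over the circle of centre $y$ and radius $r$ is therefore at least $r/(\pi A)$. It is convex in $r$, so its derivative is at least $1/(\pi A)$. Consequently the nonnegative measure $\Delta\varphi$ gives mass at least $2A^{-2}$ to the closed disc of centre $y$ and radius $1/A$. It remains to convolve $\varphi$ with a mollifier at scale $1/A$ which is at least $cA^2$ on the disc of radius $(1+\sqrt N)/A$, and to multiply by a constant.
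\end{proof}

The next lemma uses Hedberg's argument \cite{He}.

\begin{lemma}\label{lemmorrey}
Let $2s<\gamma<N$ and $\Lambda,\eta>0$. Let $\Omega(t)$ be the set of $x$ such that $\int_{B(x,r)}\rho(t)\le\Lambda r^\gamma$ for all $r\le1$. Then $\int_{\Omega(t)}P\le\eta K(t)+C_{\Lambda,\eta}$.
\end{lemma}

\begin{proof}
For almost every $x\in\Omega(t)$ and all $r\le1$, comparing $\psi(x)$ with its mean over $B(x,r)$ gives
\[
|\psi(x)|\le Cr\,\M(|\nabla\psi|)(x)+C_\Lambda r^{(\gamma-N)/2}.
\]
If $|\psi(x)|$ is large, choose $r$ so that the last term equals $|\psi(x)|/2$. This yields $|\psi|^{2+4/(N-\gamma)}\le C_\Lambda\M(|\nabla\psi|)^2$ at $x$. The exponent exceeds $p+1=2+4/(N-2s)$. Hence, for any $\eta'>0$, we have $P\le\eta'\M(|\nabla\psi|)^2+C_{\Lambda,\eta'}\rho$ on $\Omega(t)$. We integrate and use the boundedness of $\M$ on $L^2$.
\end{proof}

\begin{lemma}\label{lemode}
Let $G(T):=\int_0^T(T-t)K(t)\,dt$. If
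\begin{equation}\label{riccati}
G(T)\le C\Bigl(T^2+\int_0^T\sqrt{K}\,dt\Bigr)\quad\text{for all }T\ge1,
\end{equation}
then \eqref{average} holds.
\end{lemma}

\begin{proof}
The last integral is at most $\sqrt{TG'(T)}$. Suppose that $G(T_0)>\Lambda T_0^2$ with $T_0\ge1$ and $\Lambda$ large. On $[T_0,2T_0]$ we have $G(T)\ge\Lambda T^2/4$, so \eqref{riccati} gives $G'\ge cG^2/T_0$ with $c$ independent of $\Lambda$. Integrating, $1/G(T_0)\ge c$, which is false for large $\Lambda$. Thus $G(T)\le\Lambda T^2$, and $\int_0^TK\le G(2T)/T\le4\Lambda T$.
\end{proof}

\section{Global solutions on $\R^N$}\label{secRN}

\subsection{A virial inequality for $s\le1/2$}

\begin{proposition}\label{proplow}
Let $s\le1/2$, $i>d$ and $\eta>0$. There is $C_\eta$ such that, for all $T>0$,
\[
-\int_0^TQ_i(\psi)\,dt\le\eta\int_0^TK\,dt+C_\eta\bigl(1+\sqrt{K(T)}\bigr).
\]
\end{proposition}

\begin{proof}
Write $z=x_i$ and let $x'$ denote the other variables. We fix $\kappa\in(0,1)$ small and $L$ large, depending on $\eta$ and not on $T$. The marginal $n^0:=\int\rho\,dx'$ belongs to $C([0,T],W^{1,1}(\R))$, hence is uniformly continuous. Choose a mollifier in $z$ supported in an interval so short that $n^0(t,\cdot)$ oscillates by less than $\kappa$ on its translates. Let $n$, $j$ and $\Sigma$ be the mollifications of
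\[
n^0,\qquad\int J_i\,dx',\qquad4\int(|\partial_z\psi|^2-P)\,dx'.
\]
By \eqref{mass} and \eqref{momentum}, $n_t+j_z=0$ and $j_t+(\Sigma-n_{zz})_z=0$. So there is a $C^2$ function $U(t,z)$ with
\[
U_z=\int_{-\infty}^zn,\qquad U_t=-\int_{-\infty}^zj,\qquad U_{tt}=\Sigma-n_{zz}.
\]
The function $U_{tt}$ is bounded and integrable on $[0,T]\times\R$.

\medskip
{\bf Step 1:} A concave functional of $n$.

For $\eps>0$, let $Z(t,\zeta)$ be the largest maximizer in
\[
U^\eps(t,\zeta):=\max_{z\in\R}\Bigl(U(t,z)-\frac\eps2(z-\zeta)^2\Bigr).
\]
By Taylor's formula, $z$ is a maximizer if and only if $\zeta=z-U_z(t,z)/\eps$ and $n^*(t,z)\le\eps$, where
\[
n^*:=\sup_{h\in\R}n_h\ge n,\qquad n_h(t,z):=2\int_0^1(1-\theta)\,n(t,z+\theta h)\,d\theta .
\]
In particular $0\le Z-\zeta\le\mu/\eps$. The maximizer is unique for almost every $\zeta$, since $\eps z$ is a subgradient of the convex function $U^\eps+\eps\zeta^2/2$. The area formula therefore gives
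\begin{equation}\label{area}
\int_\R f(Z(t,\zeta))\,d\zeta=\int_\R f\,a_\eps\,dz,\qquad a_\eps:=\Bigl(1-\frac n\eps\Bigr)\one_{\{n^*\le\eps\}} .
\end{equation}
For fixed $\zeta$, the function $U^\eps(\cdot,\zeta)$ is semiconvex. At each time $t$ it is touched from below by $U(\cdot,Z(t,\zeta))$ minus a constant. Hence $U_t(t,Z(t,\zeta))$ lies between its one-sided derivatives, and its second derivative is at least $U_{tt}(t,Z(t,\zeta))$ for almost every $t$. It follows that
\[
U_t(T,Z(T,\zeta))-U_t(0,Z(0,\zeta))\ge\int_0^TU_{tt}(t,Z(t,\zeta))\,dt .
\]
Define
\[
\mathcal A_\eps(t):=\int_\R\bigl(U_t(t,\zeta)-U_t(t,Z(t,\zeta))\bigr)d\zeta=\int_\R\int_\zeta^{Z(t,\zeta)}j\,dz\,d\zeta .
\]
Then $|\mathcal A_\eps|\le\mu\eps^{-1}\|j\|_1\le C\eps^{-1}\sqrt K$. By \eqref{area}, $\mathcal A_\eps(T)-\mathcal A_\eps(0)\le\int_0^T\!\int(1-a_\eps)U_{tt}$. We average over $\eps\in[\kappa e^{-L},\kappa]$ with the probability measure $d\eps/(L\eps)$, and call $a$ the average of $a_\eps$. This gives
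\begin{equation}\label{lowmain}
-C_{\kappa,L}\bigl(1+\sqrt{K(T)}\bigr)\le\int_0^T\!\!\int_\R(1-a)(\Sigma-n_{zz})\,dz\,dt .
\end{equation}
Moreover $0\le a\le1$, $a=0$ where $n>\kappa$, and $|a_z|\le(|n_z^*|+|n_z|)/(Ln^*)$.

\medskip
{\bf Step 2:} The term $n_{zz}$.

We need a variant of Kinnunen's estimate \cite{Ki}. Let $r:=\sqrt n$. By the Cauchy--Schwarz inequality, $\|r_z\|_2^2\le K$. We have
\[
\partial_zn_h=\frac2h\int_0^1\bigl(r(z+\theta h)^2-r(z)^2\bigr)d\theta,\qquad\int_0^1r(z+\theta h)^2d\theta\le2n_{2h}\le2n^*,
\]
and $|r(z+\theta h)-r(z)|\le2|h|\,\M(|r_z|)(z)$. Thus $|\partial_zn_h|\le C\sqrt{n^*}\,\M(|r_z|)$. The functions $n_h$ are uniformly Lipschitz, so $n^*_z$ satisfies the same bound almost everywhere. Since $|n_z|\le2\sqrt{n^*}|r_z|$,
\[
\Bigl|\int(1-a)n_{zz}\Bigr|=\Bigl|\int a_zn_z\Bigr|\le\frac CL\int\M(|r_z|)^2\le\frac CLK .
\]

\medskip
{\bf Step 3:} Conclusion.

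By the choice of the mollifier,
\[
\int(1-a)\Sigma\,dz\le4Q_i(\psi)+4\int_{\{n^0\le2\kappa\}}P\,dx .
\]
The condition $s\le1/2$ means that $(N-1)(p-1)\le4$. So the Gagliardo--Nirenberg inequality in $\R^{N-1}$ (trivial if $N=1$) gives
\[
\int P\,dx'\le C(n^0)^{\frac{p-1}2}\int(|\nabla_{x'}\psi|^2+\rho)\,dx' .
\]
The right side of \eqref{lowmain} is then at most $\int_0^T\bigl(4Q_i(\psi)+C(\kappa^{(p-1)/2}+L^{-1})K\bigr)dt$, and the result follows.
\end{proof}

\subsection{A virial inequality for $s>1/2$}

\begin{proposition}\label{prophigh}
Let $1/2<s<1$. There is $\delta>0$ with the following property. For all $\eta,K_1>0$ there are $K_2>K_1$ and $C'$ such that, for all $T>0$,
\begin{equation}\label{high}
\delta\int_0^TK\one_{\{K\ge K_2\}}dt\le\eta\int_0^TK\,dt+\int_0^TK\one_{\{K_1<K<K_2\}}dt+C'\bigl(1+\sqrt{K(T)}\bigr).
\end{equation}
\end{proposition}

\begin{proof}
Note that $N\ge2$. We fix, depending only on $N$ and $p$,
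\[
2s<\gamma<\gamma'<2,\qquad N-2s<\tau_1<\tau_2<N-1,\qquad b:=\frac{\gamma'-\gamma}2,\qquad L:=1+\frac{2+36N}b .
\]
Next we take a large integer $A$, then a small $\eps>0$ depending on $A$, $\eta$ and $K_1$, and finally an integer $n$ which will tend to infinity. Constants $C$ are independent of $A,\eps,n,T$, and constants $C_A$ are independent of $\eps,n,T$. We put $\eta_A:=A^{\gamma'/2-1}$, which tends to $0$ as $A\to\infty$. The proof has five steps.

\medskip
{\bf Step 1:} Construction of the vector field.

Let $\ell_j:=A^{-j}$ and $k(x):=\exp(-\sqrt{1+|x|^2})$. At each time, define for $j\ge0$
\[
m_j(x):=\int k\Bigl(\frac{x-y}{\ell_j}\Bigr)\rho(y)\,dy,\qquad e_j(x):=\int k\Bigl(\frac{x-y}{\ell_j}\Bigr)|\nabla\psi(y)|^2dy .
\]
As $|\nabla k|\le k$, these positive functions satisfy
\begin{equation}\label{loglip}
|\nabla\log m_j|\le\ell_j^{-1},\qquad|\nabla\log e_j|\le\ell_j^{-1},\qquad|\partial_tm_j|\le2\ell_j^{-1}\sqrt{m_je_j}.
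\end{equation}
Let $\vartheta(\beta):=\min\{1,(L+1-\beta)_+\}$ and
\begin{gather*}
u_j:=\gamma j+\log_Am_j,\qquad w_j:=\min\{1,2^{u_j}\},\qquad\beta_j:=\eps\sum_{i<j}w_i,\\
\omega_j:=\eps w_j\vartheta(\beta_j),\qquad\bar\omega_j:=\eps w_j\one_{\{\beta_j\le L+1\}}.
\end{gather*}
The number $\omega_j\le\bar\omega_j\le\eps$ will be the size of the correction at scale $\ell_j$, and $\vartheta$ limits the total size. From $m_{j+1}\le m_j$ we get
\begin{equation}\label{slow}
u_{j+1}\le u_j+2,\qquad\bar\omega_{j+1}\le4\bar\omega_j .
\end{equation}

Let $\D_j$ be the family of the cubes $q=x_q+\ell_j[-1,1]^N$ with $x_q\in\ell_j\Z^N$. Take $0\le\chi\in C_c^\infty((-1,1)^N)$ whose integer translates sum to $1$. For $q\in\D_j$ we write
\[
\xi_q(x):=\frac{x-x_q}{\ell_j},\quad\chi_q:=\chi\circ\xi_q,\quad k_q:=k\circ\xi_q,\quad\hat\omega_q:=\sup_q\bar\omega_j,
\]
and we denote by $m_q,e_q,\omega_q$ the values of $m_j,e_j,\omega_j$ at $x_q$. For $A'\ge6$ and $\xi\in[-1,1]^N$ we have $k(A'(\xi-y))\le Ce^{-A'|\xi-y|/2}k(y)^3$. Hence
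\begin{equation}\label{children}
\sum_{q'\in\D_j,\ x_{q'}\in q}k_{q'}\le Ck_q^3\qquad\text{for }q\in\D_i,\ i<j .
\end{equation}
If $|y-x|\le R\ell_j$, then \eqref{loglip} gives $w_j(y)\le e^{R/2}w_j(x)$ and $|\beta_j(y)-\beta_j(x)|\le\eps R$. Since $\eps w_j=\beta_{j+1}-\beta_j$, it follows that $\sum_j\sup_{B(x,R\ell_j)}\bar\omega_j\le e^{R/2}(L+2+R)$. Summing over the integers $R$ against $CR^Ne^{-R}$, we obtain
\begin{equation}\label{carleson}
\sum_q\hat\omega_qk_q\le C\quad\text{on }\R^N,\qquad\text{and hence}\qquad\sum_q\hat\omega_qe_q\le CK .
\end{equation}

We now select the planes in which the corrections act. Let $\mathcal C$ be the compact set of symmetric matrices $B\ge0$ with $\tr B\le\tau_2$. As $\tau_2<N-1$, each $B\in\mathcal C$ has two eigenvalues smaller than $1$. Let $\Pi$ project onto a corresponding plane of eigenvectors. For all symmetric $B'$ near $B$,
\begin{equation}\label{planes}
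\Gamma_A|\Pi e|^2\le\eta_A\quad\text{for every unit eigenvector $e$ of $B'$ with eigenvalue at least }1 .
\end{equation}
By compactness there are $r_A>0$, finitely many projections $\Pi_l$, and smooth compactly supported functions $g_l\ge0$ of a symmetric matrix, with two properties. First, $\sum_lg_l\le1$, with equality on $\mathcal C$. Second, \eqref{planes} holds for $\Pi_l$ whenever $B'$ is within $r_A$ of the support of $g_l$.

For $q\in\D_j$, $\xi\in A^{-1}\Z^N\cap[-1,1]^N$ and $\theta\in[1,2]$, put
\[
r_q(\xi):=\frac{m_{j+1}(x_q+\ell_j\xi)}{m_q},\qquad S_q(\theta):=\{\xi:r_q(\xi)>\theta A^{-\gamma'}\}.
\]
By \eqref{children}, $\sum_\xi r_q(\xi)\le C$, so that $\#S_q(\theta)\le CA^{\gamma'}$. We call $q$ \emph{active} if $S_q(1)\neq\emptyset$. Starting from $B_0:=0$, and using Lemma \ref{lemconvex}, we define for $j<n$ and $q\in\D_j$
\begin{align*}
\phi_q&:=\sum_lg_l(B_j(x_q))\int_1^2\phi_{\Pi_l,S_q(\theta)}\,d\theta,\\
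Y_q&:=\ell_j\,\omega_q\,(\nabla\phi_q)\circ\xi_q,\qquad B_{j+1}:=B_j+\sum_{q\in\D_j}\chi_q\,DY_q .
\end{align*}
The matrices $DY_q$ are symmetric and nonnegative, $|Y_q|\le C\eta_A\ell_j\omega_q$, and $Y_q=0$ unless $q$ is active. The integral in $\theta$ is a finite combination of fixed functions, with coefficients which are Lipschitz functions of $r_q$. Finally, set
\[
\tilde m_q:=\int k_q^3\rho,\qquad[f]_q:=f-\frac{k_q^3}{\tilde m_q}\int f\rho,\qquad X_q:=[\chi_qY_q]_q,\qquad X:=\sum_{j<n}\sum_{q\in\D_j}X_q .
\]
Then $\int X_q\,\rho=0$ and, for $0\le i\le3$,
\begin{equation}\label{Xq}
|D^iX_q|\le C_A\omega_q\ell_j^{1-i}k_q^3,\qquad|DX_q-\chi_qDY_q|\le C\eta_A\omega_qk_q^3 .
\end{equation}
Together with \eqref{carleson} this gives
\begin{equation}\label{X}
|X|\le C_A\eps,\qquad|DX-B_n|\le C\eta_A .
\end{equation}

\medskip
{\bf Step 2:} There is $\Lambda$, independent of $n$ and $t$, such that
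\begin{itemize}
\item[(a)] $0\le B_n\le(1+C\eta_A)\mathrm{Id}$;
\item[(b)] $B_n\le\eta_A\mathrm{Id}$ whenever $K(t)\le K_1$;
\item[(c)] if $\tr B_n(x)<\tau_1$, then $m_j(x)\le\Lambda\ell_j^\gamma$ for all $j\le n$.
\end{itemize}

By construction $|\nabla B_j|\le C_A\eps/\ell_j$. Therefore, for $x\in q\in\D_j$,
\begin{equation}\label{Bclose}
|B_j(x)-B_j(x_q)|+|B_{j+1}(x)-B_j(x_q)|\le C_A\eps .
\end{equation}
Suppose that the largest eigenvalue of $B_{j+1}(x)$ is at least $1$, with unit eigenvector $e$. For small $\eps$, \eqref{Bclose} and \eqref{planes} give
\[
e\cdot(B_{j+1}-B_j)(x)\,e\le\eta_A\sum_{q\in\D_j}\omega_q\chi_q(x).
\]
By induction on $j$ and \eqref{carleson}, we get (a).

If $K\le K_1$, the H\"older and Sobolev inequalities give $m_j\le CK_1\ell_j^{\gamma'}$. Then $u_j\le\log_A(CK_1)-2bj$, so $\sum_j\sup w_j$ is bounded in terms of $K_1$. Thus (b) holds for small $\eps$.

To prove (c), let $\tr B_n(x)<\tau_1$. By \eqref{Bclose}, $B_j(x_q)\in\mathcal C$ whenever $x\in q\in\D_j$ and $j<n$. Call an index $j<n$ \emph{heavy} if $u_{j+1}(x)\ge u_j(x)-b$, that is, if $m_{j+1}(x)\ge A^{b-\gamma'}m_j(x)$. In this case, for each $q\in\D_j$ containing $x$, \eqref{loglip} shows that the grid point nearest to $\xi_q(x)$ lies in $S_q(2)$, because $A$ is large. Hence $\Delta\phi_q(\xi_q(x))\ge1$. If moreover $\beta_j(x)\le L-1$, then $\omega_q\ge\eps w_j(x)/2$, and so
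\begin{equation}\label{progress}
\tr(B_{j+1}-B_j)(x)\ge\eps w_j(x)/2 .
\end{equation}
Let $\Phi(u):=\int_{-\infty}^u\min\{1,2^v\}dv$. At the point $x$, the increment $\Phi(u_{j+1})-\Phi(u_j)$ is at most $8w_j$ by \eqref{slow}, and at most $-bw_j/2$ if $j$ is not heavy. Suppose that $i\le n$ and $\beta_j(x)\le L-1$ for all $j<i$. Summing the increments, and using \eqref{progress} and $m_0\le\mu$, we find for small $\eps$
\[
\eps\Phi(u_i)+\frac b2\beta_i\le\eps\Phi(u_0)+9\eps\sum_{j<i,\ j\text{ heavy}}w_j\le1+18N .
\]
By the choice of $L$, $\beta_i(x)\le L-1$. So the last estimate holds for all $i\le n$ by induction. As $\Phi(u)\ge u$, it gives $u_i(x)\le(1+18N)/\eps$, which is (c).

\medskip
{\bf Step 3:} For almost every $t$, $\int\partial_tX\cdot J\le(C\eta_A+C_A\sqrt\eps)K$.

Each $X_q$ is a finite combination of fixed smooth fields, with coefficients which are locally Lipschitz in $t$. Let $v_q:=\tilde m_q^{-1}\int k_q^3J$, so that $\tilde m_q|v_q|^2\le4e_q$. Differentiating $\int X_q\rho=0$ and using \eqref{mass}, we get $\int\rho\,\partial_tX_q=-\int DX_q\,J$. Also $[\partial_tX_q]_q=[\chi_q\partial_tY_q]_q$, because $[k_q^3]_q=0$. These two facts give
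\begin{equation}\label{timeder}
\int\partial_tX_q\cdot J=\int Z_q\cdot J-\int\rho\,v_q\cdot DX_q\,v_q,\qquad Z_q:=\bigl[\chi_q\partial_tY_q-(DX_q)^Tv_q\bigr]_q .
\end{equation}
Since $DY_q\ge0$, \eqref{Xq} shows that $-\int\rho\,v_q\cdot DX_q\,v_q\le C\eta_A\omega_qe_q$. By \eqref{carleson}, these terms add up to at most $C\eta_AK$.

To estimate $Z_q$, put
\[
W_j(x):=\sum_{i\le j}2^{j-i}\ell_i^{-1}\sqrt{e_i(x)/m_i(x)} .
\]
By \eqref{loglip}, $W_j$ varies by a bounded factor on each $q\in\D_j$, and $|\partial_tu_j|+|\partial_t\beta_j|\le CW_j$. By \eqref{loglip} and \eqref{children}, $|\partial_tr_q|\le C_AW_j(x_q)$. We claim that $|\partial_tB_j|\le W_j$. If this holds for $j$, then for small $\eps$
\[
|\partial_tB_{j+1}|\le(1+C_A\eps)W_j\le2W_j\le W_{j+1},
\]
which proves the claim. If $q$ is active, \eqref{children} gives $m_q\le C_A\tilde m_q$, hence $|v_q|\le C_A\ell_jW_j(x_q)$. If it is not, $DX_q=0$. We conclude that
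\begin{equation}\label{Zq}
\int Z_q\,\rho=0,\qquad|Z_q|+\ell_j|\nabla Z_q|\le z_qk_q^3,\qquad z_q:=C_A\,\bar\omega_j(x_q)\,\ell_jW_j(x_q).
\end{equation}
By the Cauchy--Schwarz inequality and \eqref{slow},
\[
z_q^2\le C_A\eps\sum_{i\le j}(8/A)^{j-i}\Bigl(\frac{\bar\omega_ie_i}{m_i}\Bigr)(x_q).
\]
For fixed $i\le j$, we group the points $x_q$ according to the cubes of $\D_i$ which contain them. Using \eqref{loglip}, \eqref{children} and then \eqref{carleson}, we get
\begin{equation}\label{squares}
\sum_qz_q^2m_q\le C_A\eps\sum_{i\le j}(8/A)^{j-i}\sum_{q'\in\D_i}\hat\omega_{q'}e_{q'}\le C_A\eps K .
\end{equation}

Let $F_j:=\sum_{q\in\D_j}Z_q$ and $H_j:=\sum_{q\in\D_j}z_qk_q$. Then
\[
|F_j|+\ell_j|\nabla F_j|\le H_j,\qquad|\nabla H_j|\le H_j/\ell_j,\qquad\int H_j^2\rho\le C\sum_{q\in\D_j}z_q^2m_q .
\]
For $i<j$ and $q\in\D_j$, the cancellation in \eqref{Zq} yields
\[
\Bigl|\int F_i\cdot Z_q\,\rho\Bigr|=\Bigl|\int\bigl(F_i-F_i(x_q)\bigr)\cdot Z_q\,\rho\Bigr|\le A^{i-j}\int|\xi_q|e^{|\xi_q|}H_i\,z_qk_q^3\rho\le CA^{i-j}\int H_i\,z_qk_q\rho .
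\]
Therefore, by \eqref{squares},
\[
\int\Bigl|\sum_qZ_q\Bigr|^2\rho\le C\sum_{i,j}A^{-|i-j|}\int H_iH_j\,\rho\le C_A\eps K .
\]
Since $|J|\le2\sqrt\rho\,|\nabla\psi|$, we obtain $|\sum_q\int Z_q\cdot J|\le C_A\sqrt\eps\,K$. In view of \eqref{timeder}, Step 3 is proved.

\medskip
{\bf Step 4:} $\int\rho\,|\Delta\dv X|\le C_A\eps K$.

By \eqref{Xq}, it suffices to bound the sum of $\ell_j^{-2}m_q$ over all active cubes by $C_AK$. Let $\psi_j$ be the convolution of $\psi$ with an even, compactly supported mollifier at scale $\ell_j$. Then $|\psi_j|^2\le C\ell_j^{-N}m_j$. Let $q\in\D_j$ be active, and let $q'\in\D_{j+1}$ have centre $x_q+\ell_j\xi$ with $\xi\in S_q(1)$. Then
\[
\int k_{q'}|\psi|^2>A^{-\gamma'}m_q,\qquad\text{whereas}\qquad\int k_{q'}|\psi_j|^2\le CA^{-N}m_q
\]
by \eqref{loglip}. As $N>\gamma'$ and $A$ is large, this implies $m_q\le C_A\int k_q|\psi-\psi_j|^2$. The sum in question is thus at most $C_A\sum_j\ell_j^{-2}\|\psi-\psi_j\|_2^2$. By Plancherel's theorem, this is bounded by
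\[
C_A\int\sum_j\ell_j^{-2}\min\{1,|\ell_j\zeta|^4\}\,|\hat\psi(\zeta)|^2d\zeta\le C_AK .
\]

\medskip
{\bf Step 5:} Conclusion.

We may assume that $\eta$ is small. Let $\mathcal A(t):=\frac14\int X\cdot J$. By \eqref{X}, $|\mathcal A|\le C\sqrt K$. We apply \eqref{momentum} to each $X_q$ and sum over $q$. For fixed $n$, the estimates above show that all the sums converge absolutely, with bounds locally uniform in $t$. Taking $A$ large and then $\eps$ small, \eqref{X} and Steps 3 and 4 give
\[
\mathcal A'(t)\le\int\nabla\bar\psi\cdot B_n\nabla\psi-\int P\tr B_n+\frac\eta4K .
\]
Let $\Omega_n(t):=\{x:m_j(x)\le\Lambda\ell_j^\gamma\text{ for all }j\le n\}$. By Step 2,
\[
\mathcal A'(t)\le K\one_{\{K>K_1\}}-\tau_1\int_{\R^N\setminus\Omega_n(t)}P+\frac\eta2K .
\]
We integrate over $[0,T]$ and let $n\to\infty$. The sets $\Omega_n(t)$ decrease to a set $\Omega_\infty(t)$, and
\[
-C\bigl(1+\sqrt{K(T)}\bigr)\le\int_0^T\Bigl(K\one_{\{K>K_1\}}-\tau_1\int_{\R^N\setminus\Omega_\infty(t)}P+\eta K\Bigr)dt .
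\]
Define $\delta>0$ by $\tau_1=(1+2\delta)(N-2s)$. Lemma \ref{lemmorrey} applies to $\Omega_\infty(t)$, with a larger $\Lambda$. Together with \eqref{energy}, it provides $K_2>K_1$ such that $\tau_1\int_{\R^N\setminus\Omega_\infty(t)}P\ge(1+\delta)K$ whenever $K\ge K_2$. This proves \eqref{high}.
\end{proof}

\subsection{Proof of Theorems \ref{thmblowup} and \ref{thmglobal}}

\begin{proof}[Proof of Theorem \ref{thmglobal}]
For $i\le d$, \eqref{virial} gives
\begin{equation}\label{confined}
\int_0^T(T-t)Q_i(\psi)\,dt\ge-C(1+T),
\end{equation}
so that \eqref{meanvirial} holds for these $i$. For the remaining assertions we distinguish two cases.

\medskip
{\bf Case 1:} $s\le1/2$.

Integrating Proposition \ref{proplow} in $T$, we have for $i>d$
\begin{equation}\label{free}
\int_0^T(T-t)Q_i(\psi)\,dt\ge-\eta G(T)-C_\eta\Bigl(T+\int_0^T\sqrt K\,dt\Bigr).
\end{equation}
By \eqref{energy}, $\sum_iQ_i\le K-N\int P\le C-\frac{2s}{N-2s}K$. Summing \eqref{confined} and \eqref{free} over $i$, with $\eta$ small, we get \eqref{riccati} and thus \eqref{average}. The right side of \eqref{free} is then at least $-C\eta T^2-C_\eta T$ for $T\ge1$. Since $\eta$ is arbitrary, \eqref{meanvirial} follows.

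\medskip
{\bf Case 2:} $s>1/2$.

Proposition \ref{prophigh} with $\eta=\delta/2$ gives $\int_0^TK\le C(1+T+\sqrt{K(T)})$. Integrating in $T$, we get \eqref{riccati} and thus \eqref{average}. Next we show that, for every $\eta>0$, there is $\bar K$ such that
\begin{equation}\label{equi}
\limsup_{T\to\infty}\frac1T\int_0^TK\one_{\{K\ge\bar K\}}dt\le C\eta .
\end{equation}
Take an integer $l\ge1/\eta$. Applying Proposition \ref{prophigh} successively $l$ times, we obtain $K_1<\dots<K_{l+1}=:\bar K$ such that \eqref{high} holds for each consecutive pair. The average of these $l$ inequalities gives
\[
\delta\int_0^TK\one_{\{K\ge\bar K\}}dt\le2\eta\int_0^TK\,dt+C_\eta\bigl(1+\sqrt{K(T)}\bigr).
\]
By \eqref{average}, each interval $[T,2T]$ with $T\ge1$ contains a time at which $K\le C$. Using the last inequality at that time proves \eqref{equi}.

Let $i>d$. Take a smooth $f\ge0$ on $\R$, constant near $\pm\infty$, with $f''\le1$ and $f(z)=z^2/2$ for $|z|\le1$. Put $f_R(x):=R^2f(x_i/R)$. By \eqref{mass} and \eqref{momentum},
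\begin{equation}\label{localized}
\frac14\frac{d^2}{dt^2}\int f_R\,\rho\le Q_i(\psi)+C\int_{|x_i|\ge R}P+CR^{-2}.
\end{equation}
At $t=0$, dominated convergence gives $\int f_R\rho=o(R^2)$ and $\int\nabla f_R\cdot J=o(R)$. We choose $R=\lambda T$ with $\lambda$ large, and let $T\to\infty$. By \eqref{mass} and \eqref{average},
\[
\sup_{t\le T}\int_{|x_i|\ge R}\rho(t)\le\int_{|x_i|\ge R/2}\rho(0)+\frac CR\int_0^T\sqrt K\,dt\le o(1)+\frac C\lambda .
\]
Hence, by the H\"older and Sobolev inequalities, we can fix $\lambda$ so that, for large $T$, $\int_{|x_i|\ge R}P\le\eta$ at all times $t\le T$ with $K(t)\le\bar K$. At the other times we use $\int P\le CK$ and \eqref{equi}. Integrating \eqref{localized} twice, we see that the lower limit in \eqref{meanvirial} is at least $-C\eta$. As $\eta$ is arbitrary, the theorem is proved.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmblowup}]
If $T^+=\infty$, the assumption contradicts \eqref{meanvirial}. In case (i), we have $\sum_iQ_i(\psi)\le2E(\psi_0)<0$. In case (ii), recall that $R$ is an extremal of the Gagliardo--Nirenberg inequality \cite{We}. So the equality $\|\nabla\psi(t)\|_2=\|\nabla R\|_2$ would imply $E(\psi_0)\ge E(R)$. Hence $\|\nabla\psi(t)\|_2>\|\nabla R\|_2$ for all $t$. For $d=0$,
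\[
(N-2s)\sum_iQ_i(u)=2NE(u)-2s\|\nabla u\|_2^2,
\]
and this quantity vanishes at $u=R$. At $u=\psi(t)$ it is therefore at most $2N(E(\psi_0)-E(R))<0$.
\end{proof}

\section{The partial confinement on $\R^3$}\label{secR3}

From now on $N=3$, $d=2$ and $0<\mu<\mu_1$, so that $s=(3p-7)/(2p-2)$. We write $y=(x_1,x_2)$ and
\[
D(u):=\|\nabla_yu\|_2^2,\qquad W(u):=\int_{\R^3}V|u|^2dx,\qquad I(u):=\frac{\|u\|_{p+1}^{p+1}}{p+1}-\frac12\|\partial_3u\|_2^2 .
\]
Heisenberg's inequality reads $DW\ge M^2$. Along the dilation \eqref{dilation},
\[
E(u^a)=\frac12D(u)a^2+\frac12W(u)a^{-2}-I(u)a^\sigma .
\]
The derivative at $a=1$ is $\mathcal Q:=D-W-\sigma I$, and a direct computation gives
\begin{equation}\label{QF}
\mathcal Q=Q_1+Q_2+\frac{Q_3}{1-s}=2(E-F),\qquad\text{where}\quad F:=W+\frac s{1-s}I .
\end{equation}
Optimizing \eqref{gn} over the dilations in $x_3$, we have
\begin{equation}\label{anisogn}
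\|u\|_{p+1}^{p+1}\le CD(u)^{\frac{p-1}2}\|\partial_3u\|_2^{\frac{p-1}2}M(u)^{\frac{5-p}4}.
\end{equation}
Since $p<5$, upper bounds on $M$, $D$ and $-I$ therefore imply a bound on $\|\partial_3u\|_2$.

\subsection{A minimax characterization of $m_\mu$}

Let
\[
K_*:=\Bigl(\frac{3p-3}{2p+2}C_{p+1}\Bigr)^{-\frac4{3p-7}}\mu^{-\frac{5-p}{3p-7}},\qquad\Theta:=\frac{sK_*}{3\mu}.
\]
By \eqref{gn}, $\|\nabla u\|_2^2\ge K_*$ on $\partial\G_\mu$, and
\begin{equation}\label{freebarrier}
M(u)\le\mu,\quad\|\nabla u\|_2^2=K_*\quad\Longrightarrow\quad\tfrac12D(u)-I(u)\ge\Theta\mu .
\end{equation}

\begin{lemma}\label{lemrange}
We have $\Theta>1$ and
\begin{equation}\label{range}
\frac{m_\mu}\mu\ge\Theta+\frac s{6\Theta}>\frac2s-1>2-s .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{mu1}, $\Theta=2^{1/s^2-1}(\mu_1/\mu)^{1/s}$. With $x:=1/s-1>0$ this gives
\[
\Theta>2^{2x+x^2}\ge1+1.38x+1.65x^2 .
\]
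On $\partial\G_\mu$ we have $E=\frac s3\|\nabla u\|_2^2+\frac12W$ and $W\ge\mu^2/\|\nabla u\|_2^2$. The resulting lower bound increases with $\|\nabla u\|_2^2\ge K_*$, which proves the first inequality.

The second one is clear if $\Theta\ge2/s-1=1+2x$. Otherwise $x<0.38$ and $\Theta<1.76$, so that $s/(6\Theta)>0.068$, while $1+2x-\Theta<0.62x-1.65x^2<0.059$. The third one amounts to $(1-s)(2-s)>0$.
\end{proof}

\begin{lemma}\label{lemwidth}
Let $0\le u\in H\setminus\{0\}$ be radially nonincreasing in $y$ and solve $-\Delta u+Vu+\lambda u=u^p$ for some $\lambda\in\R$. Then $W(u)\le M(u)$.
\end{lemma}

\begin{proof}
By elliptic theory, $u$ is bounded and positive. Thus $(-\Delta+V)u\in H$, whence $\xi:=\partial_1u+x_1u\in H$. The operator $L_-:=-\Delta+V+\lambda-u^{p-1}$ is nonnegative, because $L_-u=0$. Moreover
\[
(L_-+2)\xi=(p-1)u^{p-1}\partial_1u\le0\quad\text{in }\{x_1>0\},
\]
and $\xi=0$ on $\{x_1=0\}$. Testing with $\xi_+\one_{\{x_1>0\}}$ shows that $\xi\le0$ in $\{x_1>0\}$. As $\xi$ is odd in $x_1$, we get $W(u)-M(u)=2\int x_1u\,\xi\le0$.
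\end{proof}

\begin{lemma}\label{lempath}
Let $0\le u\in H$ with $M(u)\le\mu$ and $I(u)>0$, and let $a_0:=(W(u)/D(u))^{1/4}$. Then
\[
m_\mu\le\mu-M(u)+\max\Bigl\{\sqrt{D(u)W(u)},\ \sup_{a\ge a_0}E(u^a)\Bigr\}.
\]
\end{lemma}

\begin{proof}
For $f,g\ge0$ put $f\oplus g:=\sqrt{f^2+g^2}$. This operation is continuous in $H$. The mass is additive for it, and $E$ and $E_0$ are subadditive. We call $\theta\mapsto\sqrt{1-\theta}\,f\oplus\sqrt\theta\,g$ the segment from $f$ to $g$.

Let $\eps>0$. Since the bottom of the spectrum of $-\Delta+V$ is $2$, there is $g\ge0$ with $M(g)=\mu-M(u)$ and $E_0(g)\le M(g)+\eps$. For $0<t\le1$ let $f_t(x):=\sqrt t\,u^{a_0}(y,tx_3)$. From $I(u)>0$ and $p<5$ we get $E(f_t)\le\sqrt{D(u)W(u)}$. Also $E_0(f_{t_0})\le\sqrt{D(u)W(u)}+\eps$ for some small $t_0$.

We start from $w_0$ and follow the segment to $f_{t_0}\oplus g$. We continue with $f_t\oplus g$ for $t_0\le t\le1$, and then with $u^a\oplus g$ for $a\ge a_0$, until we reach a function $w_2$ with negative energy. Along this path, $E$ does not exceed the larger of $E_0(w_0)$ and the claimed bound plus $2\eps$.

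Both $w_1$ and $w_2$ lie outside $\G_\mu$, so their energies decrease under the dilation $w\mapsto t^{3/2}w(t\,\cdot)$, $t\ge1$. For large $t$, this dilation sends the whole segment from $w_2$ to $w_1$ into $\{E<0\}$. So $w_2$ can be joined to $w_1$ within $\{E<\nu_\mu\}$. Since $E_0(w_0)<\nu_\mu\le m_\mu$ and $\eps$ is arbitrary, the lemma follows.
\end{proof}

\begin{proposition}\label{propbarrier}
Let $I_*:=\dfrac{(1-s)^2}{s(2-s)}\,m_\mu$. If $u\in S_\mu$ and $I(u)\le I_*$, then $\sup_{a\ge1}E(u^a)\ge m_\mu$.
\end{proposition}

\begin{proof}
If $I(u)\le0$ the supremum is infinite. For $0<\tau\le I_*$, put
\begin{gather*}
h_{u,\tau}(a):=\tfrac12D(u)a^2+\tfrac12W(u)a^{-2}-\tau a^\sigma,\\
e(\tau):=\inf\Bigl\{\mu-M(u)+\max_{a\ge1}h_{u,\tau}(a):M(u)\le\mu,\ I(u)\ge\tau\Bigr\}.
\end{gather*}
It suffices to show that $e(\tau)\ge m_\mu$. The map $u\mapsto u^a$ is a bijection between the admissible sets for $\tau$ and for $a^\sigma\tau$, and it only moves the left end of the interval of maximization. Hence $e$ is continuous.

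\medskip
{\bf Step 1:} $e(\tau)>(2/s-1)\mu$ for small $\tau$.

Let $u$ be admissible, and let $\mathcal E$ be the maximum over $a>0$ of $\frac12D(u)a^2-\tau a^\sigma$. By \eqref{freebarrier}, $\mathcal E\ge\Theta\mu$. At the maximum point we have $\mathcal E=\frac s2D(u)a^2=\frac s{1-s}\tau a^\sigma$. So $a\ge1$ there if $\tau$ is small, independently of $u$. By Heisenberg's inequality,
\[
\mu-M(u)+h_{u,\tau}(a)\ge\mu-M(u)+\mathcal E+\frac{sM(u)^2}{4\mathcal E}\ge\Bigl(\Theta+\frac s{4\Theta}\Bigr)\mu,
\]
and we conclude by \eqref{range}.

\medskip
{\bf Step 2:} $e(\tau)$ is attained at some $u\ge0$, and the largest maximizer $a_*$ of $h_{u,\tau}$ on $[1,\infty)$ satisfies $W(u)\le a_*^2M(u)$.

By rearrangement, there is a minimizing sequence of nonnegative functions which are radially nonincreasing in $y$ and in $x_3$. It is bounded in $H$ by \eqref{anisogn}. Such a sequence is relatively compact in $L^{p+1}(\R^3)$, see \cite{Li} or \cite[Lemma 2.2]{JS}. The quadratic forms
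\[
q_a:=\tfrac12Da^2+\tfrac12Wa^{-2}-M
\]
are nonnegative, hence weakly lower semicontinuous. So a weak limit $u$ is a minimizer.

Write $h=h_{u,\tau}$. The function $a^3h'(a)$ first increases and then decreases, so $h$ has at most one local maximum in $(0,\infty)$. The set $\mathcal S$ of its maximizers on $[1,\infty)$ thus has at most two points. By minimality, no direction $\xi$ satisfies $q_a'(u)\xi<0$ for all $a\in\mathcal S$, $M'(u)\xi<0$ and $I'(u)\xi>0$. Therefore there are $\theta_a,\lambda_1,\lambda_2\ge0$, not all zero, with
\[
\sum_{a\in\mathcal S}\theta_aq_a'(u)+\lambda_2M'(u)=\lambda_1I'(u).
\]
If $\lambda_1=0$, testing with $u$ gives $\lambda_2=0$ and $q_a(u)=0$ for some $a\in\mathcal S$. Then $W(u)=a^2M(u)$ by Heisenberg's inequality. Otherwise we may take $\lambda_1=1$, and for some $\lambda\in\R$
\[
-c_1\Delta_yu-\partial_3^2u+c_2Vu+\lambda u=u^p,\qquad c_1:=\sum\theta_aa^2,\quad c_2:=\sum\theta_aa^{-2}.
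\]
If all $\theta_a$ were zero, almost every slice $u(y,\cdot)$ would be zero or a translate of a fixed one-dimensional soliton. Then $y\mapsto\|u(y,\cdot)\|_{L^2(\R)}$ would be a nonzero element of $H^1(\R^2)$ taking at most two values, which is impossible. So $c_1,c_2>0$. After a rescaling, Lemma \ref{lemwidth} gives $W(u)\le\sqrt{c_1/c_2}\,M(u)\le a_*^2M(u)$.

\medskip
{\bf Step 3:} Conclusion.

If $a_*=1$, then $h'(1)\le0$, so $h(1)\le W(u)+\frac s{1-s}\tau$. By Step 2, $e(\tau)\le\mu+\frac s{1-s}\tau$.

Suppose now that $a_*>1$ and $e(\tau)\ge(2/s-1)\mu$. Put $v:=W(u)a_*^{-2}\le M(u)$. Then
\[
h(a_*)=e(\tau)-\mu+M(u)\ge(2/s-1)v .
\]
Together with $h'(a_*)=0$, this gives
\[
D(u)W(u)=v^2+\frac2s\,v\,(h(a_*)-v)\le h(a_*)^2 .
\]
With $a_0$ as in Lemma \ref{lempath}, we have $h(a_0)<\sqrt{D(u)W(u)}\le h(a_*)$. Since $a_*$ is the only local maximum of $h$, it follows that $E(u^a)\le h(a)\le h(a_*)$ for all $a\ge a_0$. Lemma \ref{lempath} then yields $m_\mu\le e(\tau)$.

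We have shown that, for each $\tau\in(0,I_*]$,
\[
\text{either}\quad e(\tau)\ge m_\mu,\qquad\text{or}\quad e(\tau)\le\max\Bigl\{\mu+\frac s{1-s}\tau,\ \Bigl(\frac2s-1\Bigr)\mu\Bigr\}.
\]
By \eqref{range}, the last maximum is smaller than $m_\mu$. By Step 1, the second alternative fails for small $\tau$. As $e$ is continuous, the first one holds on $(0,I_*]$.
\end{proof}

\subsection{Proof of Theorem \ref{thmcigar}}

\begin{proof}[Proof of Theorem \ref{thmcigar}]
Let $\mathcal B:=\{u\in S_\mu:\sup_{a\ge1}E(u^a)<m_\mu\}$. When $I(u)>0$, the function $f(a):=F(u^a)$ is strictly convex and tends to infinity at $0$ and at $\infty$. By \eqref{QF},
\begin{equation}\label{fiber}
\frac d{da}\,\frac{E(u^a)-m_\mu}{a^2}=\frac{2(m_\mu-f(a))}{a^3},\qquad af'(a)=\sigma\bigl(f(a)-(2-s)W(u^a)\bigr).
\end{equation}
Suppose that the interval $\{f\le m_\mu\}$ is nonempty, and let $a_-$ be its left end. Then $f(a_-)=m_\mu$ and $f'(a_-)\le0$. Hence $W(u^{a_-})\ge m_\mu/(2-s)$, which means that
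\begin{equation}\label{leftend}
I(u^{a_-})\le I_* .
\end{equation}

Let $u\in S_\mu$ with $E(u)<m_\mu$. We claim that
\begin{align}
u\in\mathcal B\quad&\Longrightarrow\quad I(u)>I_*\ \text{ and }\ F(u)>m_\mu,\label{in}\\
u\notin\mathcal B\quad&\Longrightarrow\quad I(u)<I_*\ \text{ or }\ F(u)<m_\mu.\label{out}
\end{align}
Let $u\in\mathcal B$. Then $I(u)>I_*$ by Proposition \ref{propbarrier}. If we had $F(u)\le m_\mu$, then $f\le m_\mu$ on $[a_-,1]$, and \eqref{fiber} would give $E(u^a)<m_\mu$ on this interval. So $u^{a_-}\in\mathcal B$, contradicting \eqref{leftend} and Proposition \ref{propbarrier}. This proves \eqref{in}.

Let now $u\notin\mathcal B$ with $I(u)>0$. By \eqref{fiber}, $f(a)<m_\mu$ for some $a>1$. If $F(u)\ge m_\mu$, then $a_-\ge1$ and $f'(a_-)<0$. In this case \eqref{leftend} is strict, and $I(u)\le I(u^{a_-})<I_*$. This proves \eqref{out}.

\medskip
(i) By \eqref{in} and \eqref{out}, $\mathcal B$ is both open and closed in $S_\mu\cap\{E<m_\mu\}$. So $\mathcal B$ and its complement in this set are invariant under the flow. If $\psi_0\in\mathcal B$, then \eqref{QF} and \eqref{in} give
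\[
\Bigl(Q_1+Q_2+\frac{Q_3}{1-s}\Bigr)(\psi(t))\le2\bigl(E(\psi_0)-m_\mu\bigr)<0 .
\]
Theorem \ref{thmblowup}, applied to $\psi_0$ and to $\bar\psi_0$, gives blow-up in both time directions. If $\psi_0\notin\mathcal B$, then $I(\psi(t))\le\frac{1-s}sm_\mu$ by \eqref{out}. Hence $D+W=2E+2I$ stays bounded, and $-I\le E$. By \eqref{anisogn}, the solution is bounded in $H$, and thus global.

\medskip
(ii) The Pohozaev identities give $\mathcal Q(u)=0$, so $F(u)=E(u)=m_\mu$. By Lemma \ref{lemwidth} and \eqref{range}, $(2-s)W(u)<m_\mu$. Thus $I(u)>0$ and $f'(1)>0$, whence $f>m_\mu$ on $(1,\infty)$. By \eqref{fiber}, $E(u^a)<m_\mu$ for all $a>1$, and $E(u^a)\to-\infty$ as $a\to\infty$. Therefore $u^a\in\mathcal B$ for every $a>1$, and (i) applies. Finally, $u^a\to u$ in $H$ as $a\to1$.
\end{proof}

\begin{remark}
The proof of Theorem \ref{thmblowup} uses both $s>0$ and $s<1$, and says nothing about the mass critical and energy critical equations. In Theorem \ref{thmcigar}, the assumption $\mu<\mu_1$ enters only through the conditions $\Theta>1$ and $\Theta+s/(6\Theta)>2/s-1$. These hold on a larger interval of masses. The mountain pass geometry of \cite{JS} persists further still, as long as $\Theta>1$, and we have not proved strong instability for all those masses.
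\end{remark}

\end{document}
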